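# The two-term Weyl law for embedded contact homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the error in the Weyl law for ECH spectral invariants is bounded on every closed contact three-manifold. If the periodic Reeb orbits have measure zero, the error converges to −1/2 times the Ruelle invariant. This proves Hutchings's conjecture on the ECH capacities of generic star-shaped domains in $\mathbb R^4$. The main step is an $O(r)$ spectral flow estimate for irreducible solutions of Taubes's perturbed Seiberg–Witten equations.

## 1. Introduction

Let $Y$ be a closed connected three-manifold with contact form $\lambda$, contact structure $\xi$, Reeb field $R$, Reeb flow $\phi_t$ and volume $V=\int_Y\lambda\wedge d\lambda$. Fix $\Gamma\in H_1(Y)$ with $c_1(\xi)+2\,\mathrm{PD}(\Gamma)$ torsion, and fix an absolute grading $\mathrm{gr}$ on $ECH(Y,\xi,\Gamma;\mathbb Z/2)$. Throughout, $\sigma$ is a nonzero homogeneous class and $c_\sigma(\lambda)$ is its spectral invariant. Put
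$$e_\sigma(\lambda)=c_\sigma(\lambda)-\sqrt{V\,\mathrm{gr}(\sigma)} .$$

### Known results

Cristofaro-Gardiner, Hutchings and Ramos [CHR] proved $e_\sigma=o(\mathrm{gr}^{1/2})$. Sun [Su] improved this to $O(\mathrm{gr}^{125/252})$, and Cristofaro-Gardiner and Savale [CS] to $O(\mathrm{gr}^{2/5})$. To my knowledge this is still the best bound for general $Y$. The paper [CS] also asks whether $e_\sigma$ carries geometric information.

For the ECH capacities of smooth compact domains $X\subset\mathbb R^4$, Hutchings [Hu] proved the error bound $O(k^{1/4})$, and Edtmair [Ed] proved $O(1)$. Hutchings conjectured [Hu, Conj. 1.5] that a generic star-shaped $X$ satisfies
$$c_k(X)=2\sqrt{k\operatorname{vol}(X)}-\tfrac12\mathrm{Ru}(X)+o(1),\tag{1.1}$$
where $\mathrm{Ru}$ is the Ruelle invariant. Formula (1.1) was known for convex and concave toric domains without rational edges [Hu, Wo]; see [Be] for a recent account. An analogue for link spectral invariants is known for autonomous disc maps with finitely many critical values [CHMSS].

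### New results

We first define the Ruelle invariant for arbitrary $Y$. Choose a compatible complex structure $J$ and a unitary connection $B$ on $\xi$. For $0\ne v\in\xi_y$, count the turns made by $D\phi_t(v)$, $0\le t\le T$, relative to a $B$-parallel frame. The counts for two vectors differ by less than $1/2$. By the ergodic theorem, the count divided by $T$ converges almost everywhere to a function $\rho_B(y)$. Set
$$\mathrm{Ru}(\lambda)=\int_Y\rho_B\,\lambda\wedge d\lambda+\frac i{2\pi}\int_Y\lambda\wedge F_B .\tag{1.2}$$
Replacing $B$ by $B+i\vartheta$ changes the two terms by $\pm\frac1{2\pi}\int\vartheta\wedge d\lambda$, and changing $J$ alters angles by a bounded amount. So (1.2) is independent of the choices. On a homology sphere, taking $B$ trivial gives the definition in [Hu].

Let $\tau(y)\in(0,\infty]$ be the minimal period of $y$. Write $\operatorname{Av}$ for the mean value with respect to $\lambda\wedge d\lambda$, and put $\|u\|_*=V\,(\operatorname{Av}|u|^2)^{1/2}$.

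**Theorem 1.** *There is a universal constant $C$ such that for all $(Y,\lambda,\Gamma)$ as above,*
$$\mathfrak D(\lambda):=\limsup_{\mathrm{gr}(\sigma)\to\infty}\left|e_\sigma(\lambda)+\tfrac12\mathrm{Ru}(\lambda)\right|\le C\,\|1/\tau\|_* .$$

**Corollary 2.**

1. *For every contact form, $e_\sigma=O(1)$.*
2. *If the periodic orbits have measure zero, for example if $\lambda$ is nondegenerate, then*
$$c_\sigma(\lambda)=\sqrt{V\,\mathrm{gr}(\sigma)}-\tfrac12\mathrm{Ru}(\lambda)+o(1).$$
3. *Hutchings's conjecture holds. More precisely, (1.1) holds for every smooth star-shaped domain whose closed characteristics have measure zero.*
4. *If $X,X'$ are two such domains of equal volume and $\operatorname{int}X$ embeds symplectically in $X'$, then $\mathrm{Ru}(X)\ge \mathrm{Ru}(X')$.*

Parts 1 and 2 are immediate. For part 3, $c_k(X)$ is the spectral invariant of the class of grading $2k$ on $\partial X$, and $V=2\operatorname{vol}(X)$. Part 4 then follows from monotonicity of the capacities. Some hypothesis is needed in parts 2 and 3, since the error does not converge for the ball.

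### Method

As in [T1, CHR, Su, CS], the error is controlled by the difference between the grading of a Seiberg–Witten solution and its Chern–Simons invariant. In [CS] this difference is bounded by $O(r^{3/2})$ using an eta invariant. The bound $O(r)$ was known for reducible solutions [Sa].

We prove $O(r)$ for all solutions, with an explicit constant and a gain when the vortices are sparse (Proposition 3). The reason for the improvement is that low modes of the Hessian travel along Reeb orbits at unit speed. We use this in the spirit of Duistermaat–Guillemin [DG] and Ivrii [Iv].

This gives Theorem 1 with an additional error term, the Lyapunov exponent (§3). In §4 we remove that term by exchanging expanding and contracting directions, an idea of Mañé and Bochi [Bo]. Ball packings control the effect of this change on $c_\sigma$. Proposition 3 is proved in §5.

## 2. Quoted results and the main estimate

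### 2.1 ECH

We use two standard facts.

**(E1)** The number $c_\sigma(F\lambda)$ is $C^0$-continuous in the function $F>0$, and $c_\sigma(s\lambda)=s\,c_\sigma(\lambda)$ for constants $s>0$. The degree $-2$ map $U$ is an isomorphism in all large gradings [T2; KM, Ch. IX].

**(E2)** Let $\lambda_0\le\lambda_1$ be multiples of $\lambda$ by positive functions. Suppose closed balls of capacities $a_1,\dots,a_N$ embed disjointly in the open region of the symplectization between them. If $d_i\ge0$ are integers, $k=\frac12\sum(d_i^2+d_i)$ and $U^k\sigma\ne0$, then
$$c_\sigma(\lambda_1)\ge c_{U^k\sigma}(\lambda_0)+\sum d_ia_i .$$
This follows from the formula for the cobordism map in [CHR, §3.2]. That formula is written for $\lambda_0=e^{-a}\lambda_1$, and extends to any $\lambda_0$ by composing with a product cobordism.

### 2.2 The Seiberg–Witten equations

Use the metric $g=\lambda^2+\frac12d\lambda(\cdot,J\cdot)$, of volume $V/2$. Our Clifford convention is $\mathrm{cl}(b)\mathrm{cl}(b')=-b\cdot b'-\mathrm{cl}(*(b\wedge b'))$.

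The canonical spinor bundle is $S_0=\mathbb C\psi_0\oplus\xi$, on which $\mathrm{cl}(\lambda)=\operatorname{diag}(i,-i)$. Its canonical connection, with determinant connection $A_0$, is characterized by $D_0\psi_0=0$. Differentiating $\mathrm{cl}(\lambda)\psi_0=i\psi_0$ and using $D_0\psi_0=0$ gives
$$|\nabla\psi_0|\le C|\nabla R|.\tag{2.1}$$

Let $E$ be the line bundle dual to $\Gamma$. Choose a connection $A_\flat$ on $E$ with $2F_{A_\flat}+F_{A_0}=0$. Write connections on $E$ as $A=A_\flat+a$, and sections of $S_0\otimes E$ as $\psi=\alpha\psi_0+\beta$. For a small smooth 1-form $\mu$, with $|\mu|\le1$, the equations are
$$*da=r\big(\psi^\dagger \mathrm{cl}(\cdot)\psi-i\lambda\big)+i*d\mu,\qquad D_A\psi=0.\tag{2.2}$$
This is the normalization of [CS]. In [T1, CHR], $F_{A_\flat}$ is replaced by its harmonic part. That amounts to adding a fixed smooth form to $\mu$, which affects only the constants and the lower threshold for $r$ in the results quoted below.

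Put
$$\mathsf E=i\int\lambda\wedge F_A,\qquad \mathsf{cs}=-\int a\wedge da+2i\int\mu\wedge da .$$
The extended Hessian [T1, §3] acts on $(iT^*Y\oplus i\mathbb R)\oplus(S_0\otimes E)$ by
$$\mathcal L=\begin{pmatrix}\mathcal S&\sqrt{2r}\,\Psi^*\\ \sqrt{2r}\,\Psi&D_A\end{pmatrix},\qquad \mathcal S(b,c)=(*db-dc,\,-d^*b),\qquad \Psi(b,c)=\mathrm{cl}(b)\psi+c\psi .$$
Let $\mathrm{sf}$ be the real spectral flow from a fixed reference operator to $\mathcal L$.

Suppose $\lambda$ is nondegenerate, $J$ and $\mu$ are generic, and $\mathrm{gr}(\sigma)=j$. For each $r\ge1$, the max-min construction gives a solution $\mathfrak c(r)$ of (2.2). It is a limit of Floer generators of grading $j$ as the auxiliary perturbation tends to zero. We use the following properties; see [Su, §§2.1, 3.3, 5] and [CHR, §§2.2, 2.5, 2.6].

- **(M1)** The function $v(r)=\mathsf E-\mathsf{cs}/r$, evaluated at $\mathfrak c(r)$, is continuous.
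- **(M2)** The number $r_1=\inf\{s\ge1:\mathfrak c(r)\text{ is irreducible for all }r>s\}$ is finite. For $r>r_1$ outside a discrete set, $v'=\mathsf{cs}/r^2$ and $\mathrm{sf}=j+\text{const}$.
- **(M3)** If $\mathfrak c(r)$ is reducible, then $j\ge \mathrm{sf}-\dim\ker\mathcal L-\text{const}$. (The grading of a generator is bounded below by the spectral flow to its perturbed Hessian, up to a constant. Passing to the limit costs at most $\dim\ker \mathcal L$.)
- **(M4)** $\mathsf E(\mathfrak c(r))\to2\pi c_\sigma(\lambda)$ as $r\to\infty$ outside a discrete set.

The constants here are independent of $r$ and $\sigma$.

### 2.3 The grading estimate

Fix a smooth function
$$f>1+|\nabla R|+1/\tau .\tag{2.3}$$

**Convention.** The letters $C,C_k,K,\theta$ denote *universal* positive constants. Constants in $O(\cdot)$ may depend on the data $(Y,\Gamma,\lambda,J,\mu,f)$, but not on $r$, $\sigma$ or the solution. We assume $r\ge r_0$, where $r_0$ may also depend on the data.

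**Proposition 3.** *For a solution of (2.2), reducible or not, put $\varepsilon=\operatorname{Av}\big|1-|\alpha|^2\big|+r^{-1/4}$. Then*
$$\Big|\mathrm{sf}-\frac{\mathsf{cs}}{4\pi^2}\Big|+\dim\ker\mathcal L\le C\,\|f\|_*\,r\,\varepsilon^{\theta}.$$

The function $1/\tau$ is upper semicontinuous jointly in the point and the contact form, so (2.3) is an open condition. In the proof, $r_0$ and all $O(\cdot)$ constants are uniform under $C^\infty$-small changes of $(\lambda,J,\mu)$.

## 3. The Weyl law up to the Lyapunov exponent

Let $\mathfrak l(y)=\lim_{t\to\infty} t^{-1}\log\|D\phi_t|_{\xi_y}\|$, which exists almost everywhere. In this section we deduce the following from Proposition 3.

**Proposition 4.** $\mathfrak D(\lambda)\le C(\|\mathfrak l\|_*+\|1/\tau\|_*)$.

*Proof.* **Step 1: $\mathfrak D(\lambda)\le C\|f\|_*$.** The estimates in this step are uniform under small changes of the data. By (E1) we may therefore assume that (M1)–(M4) apply.

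The bounds $|\psi|^2\le1+O(1/r)$ and $|\beta|^2=O(1/r)$ of §5.1, together with (2.2), give $\mathsf E=\frac{rV}2\operatorname{Av}(1-|\alpha|^2)+O(1)$. Hence every solution satisfies
$$\mathsf E\le \frac{rV}2+O(1),\qquad \varepsilon\le\min\Big(2,\ \frac{2\mathsf E}{rV}+2r^{-1/4}\Big),\qquad \mathsf{cs}=O(r^2).\tag{3.1}$$
A reducible solution has $a=i\mu-\frac{ir}2\lambda$ up to a closed form. With $\mathsf E_\flat=-\frac i2\int\lambda\wedge F_{A_0}$, it satisfies
$$\mathsf{cs}=\frac{r^2V}4+O(1),\qquad \mathsf E-\frac{\mathsf{cs}}r=\frac{rV}4+\mathsf E_\flat-\int\mu\wedge d\lambda+O(1/r).\tag{3.2}$$

Let $j$ be large. By Proposition 3 and (3.1), no irreducible solution with $r\in[r_0,r_0+1]$ has grading $j$. So $r_1>r_0$. By (M1), $v(r_1)$ is given by (3.2). For $r>r_1$, (M2) and Proposition 3 give
$$\mathsf{cs}=4\pi^2j+e(r),\qquad |e(r)|\le C\|f\|_*\,r\,\varepsilon^\theta .\tag{3.3}$$

We now locate $r_1$. By (M3), (3.2) and Proposition 3, we have $4\pi^2j\ge r_1^2V/4-O(r_1)$. Letting $r\downarrow r_1$ in (3.1) and (3.3) gives
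$$\frac{r_1V}4-O(1)\le v(r_1)\le \frac{r_1V}2-\frac{4\pi^2j}{r_1}+O(1).$$
Together these yield $r_1=4\pi\sqrt{j/V}+O(1)$. The function $rV/4+4\pi^2j/r$ has its minimum at $4\pi\sqrt{j/V}$, so
$$\frac{r_1V}4+\frac{4\pi^2j}{r_1}=2\pi\sqrt{Vj}+O(j^{-1/2}).\tag{3.4}$$

Integrating $v'=\mathsf{cs}/r^2$ gives
$$\mathsf E(\mathfrak c(r))=v(r_1)+\frac{4\pi^2j}{r_1}+\int_{r_1}^r\frac{e(s)}{s^2}\,ds+\frac{e(r)}r .\tag{3.5}$$
Using only $e=O(r)$, we get $\mathsf E\le r_1V/2+O(1+\log(r/r_1))$. By (3.1), it follows that $\varepsilon\le C(r_1/r)^{1/4}$ for large $j$. So the integral in (3.5) is at most $C\|f\|_*$ in absolute value, and $e(r)/r\to0$. Also $|\int\mu\wedge d\lambda|\le V\le\|f\|_*$. Now (M4) and (3.4) give
$$|2\pi e_\sigma-\mathsf E_\flat|\le C\|f\|_*+O(j^{-1/2}).$$

Finally take $B=A_0$ in (1.2). By (2.1), $A_0$ differs from the projected Levi-Civita connection by at most $Cf$. The linearized flow therefore turns at speed at most $Cf$ relative to $A_0$. Thus $|\mathsf E_\flat+\pi\mathrm{Ru}|\le C\|f\|_*$, which completes Step 1.

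**Step 2: scaling.** We have $|\nabla R|\le C(1+|\mathrm{Lie}_Rg|)$, and $1/\tau$ is a decreasing limit of smooth functions. So
$$\mathfrak D(\lambda)\le C\big(V+\|\mathrm{Lie}_Rg\|_*+\|1/\tau\|_*\big).$$
Apply this to $s\lambda$ with the same $J$. The term $V$ scales by $s^2$, while the left side and the other two terms scale by $s$. Letting $s\to0$ removes the term $V$.

**Step 3: the choice of $J$.** It remains to show $\inf_J\|\mathrm{Lie}_Rg\|_*\le C\|\mathfrak l\|_*$. Fix a compatible norm on $\xi$ and put $p=\frac1n(1+\log\|D\phi_n|_\xi\|)>0$. As $n\to\infty$, $p\to\mathfrak l$ boundedly almost everywhere.

By subadditivity, $\log\|D\phi_t|_{\xi_y}\|\le|\int_0^tp(\phi_sy)\,ds|+\text{const}$ for all $y$ and $t$, with a constant depending on $n$. Hence
$$\mathfrak q_y(w)=\int_{\mathbb R}\exp\Big(-3\Big|\int_0^tp(\phi_sy)\,ds\Big|\Big)\,|D\phi_tw|^2\,dt$$
is a continuous metric on $\xi$. It is $C^1$ along the flow, and $|\mathrm{Lie}_R\mathfrak q|\le3p\,\mathfrak q$. Mollifying in flow boxes gives a smooth metric with $|\mathrm{Lie}_R\mathfrak q|\le4p\,\mathfrak q$. Its conformal class defines a $J$ with $|\mathrm{Lie}_Rg|\le Cp$. ∎

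## 4. Removing the Lyapunov exponent

**Lemma 5.** *For every $\epsilon>0$ there are contact forms $\lambda_-\le\lambda\le\lambda_+$ defining $\xi$, with volumes $V_\pm$, such that for each sign:*

*(a) $\|\mathfrak l_\pm\|_*\le\epsilon$ and $\|1/\tau_\pm\|_*\le\|1/\tau\|_*+\epsilon$.*

*(b) $|\mathrm{Ru}(\lambda_\pm)-\mathrm{Ru}(\lambda)|\le\epsilon$.*

*(c) There are numbers $a_i>0$ with $\sum a_i\le\epsilon$ and $\sum a_i^2=|V_\pm-V|$, such that any finitely many balls of capacities $a_i'<a_i$ embed disjointly in the open region between $\lambda$ and $\lambda_\pm$.*

*Proof.* It suffices to obtain $O(\sqrt\epsilon)$ in place of $\epsilon$. In this proof, $O(\cdot)$ constants are independent of $\epsilon$ and of the integer $n$ chosen below.

Choose a finite disjoint union $\Sigma$ of closed transverse discs meeting every orbit, with return times in an interval $[2t_0,t_1]$, $t_0>0$. Give the discs Darboux coordinates, and write $|\cdot|$ for area. The return map $P$ preserves area. Each iterate of $P$ is smooth off a closed null set, and $\|DP^{\pm1}\|\le M$ for some $M$. Let $\Sigma_{\rm ap}$ be the set of nonperiodic points.

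**A tower.** Put $p_\pm=\log\|DP^{\pm n}\|$. The forward and backward exponents of an $SL_2$-cocycle agree, so $(p_+-p_-)/n\to0$ almost everywhere. By Rokhlin's lemma there is $B\subset\Sigma_{\rm ap}$ such that the sets $P^iB$, $-n\le i<n$, are disjoint and cover all but area $\epsilon$ of $\Sigma_{\rm ap}$.

Let $B'\subset B$ be the set where $|p_+-p_-|\ge\epsilon n$. The function $p_+-p_-$ changes by at most $4\log M$ under $P$. So, for a fixed $c>0$, we have $|p_+-p_-|\ge\epsilon n/2$ on $P^iB'$ whenever $0\le i<c\epsilon n$. Hence $n|B'|\to0$ as $n\to\infty$.

Take $n$ large, discard $B'$, and shrink $B$ slightly to a compact set near which all $P^i$, $|i|\le n$, are smooth. Apply Vitali's theorem in a small neighbourhood of $B$. This gives a finite disjoint union $\Delta$ of arbitrarily small round discs with these properties:

- The sets $P^i\Delta$, $-n\le i<n$, are disjoint and cover all but area $3\epsilon$ of $\Sigma_{\rm ap}$. In particular $|\Delta|=O(1/n)$.
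- $|p_+-p_-|<\epsilon n$ on $\Delta$.

At the centre $z_k$ of each disc $D_k$, the singular value decomposition provides a rotation $O_k$ with $\|DP^n(z_k)\,O_k\,DP^{-n}(z_k)^{-1}\|=e^{|p_+-p_-|(z_k)}$. If the discs are small, then
$$\|DP^n(z')\,O_k\,DP^{-n}(z)^{-1}\|\le2e^{\epsilon n}\qquad(z,z'\in D_k).\tag{4.1}$$

**The perturbation.** Fix a smooth convex function $G$ with $G'=-1$ on $[0,1-\epsilon]$ and $G=0$ on $[1-\epsilon/2,\infty)$. On $D_k$ put
$$\mathcal K(z)=\vartheta_k|D_k|\,G\big(\pi|z-z_k|^2/|D_k|\big),\qquad 0<\vartheta_k\le1,$$
and put $\mathcal K=0$ elsewhere. Let $\kappa(t)\ge0$ be a bump function with integral $1$, positive exactly on an interval compactly contained in $(0,t_0)$. On the flow box $[0,t_0]\times\Sigma$, replace $\lambda=dt+\lambda_\Sigma$ by $\lambda'=\lambda\pm\kappa\mathcal K\,dt$.

The Liouville flow of $\lambda_\Sigma$ identifies the symplectization near this box with the model $(1+s)\,dt+\lambda_\Sigma$. The form $\lambda'$ is induced on the hypersurface $s=\pm\kappa\mathcal K$, which is $C^1$-close to $s=0$ when the discs are small. So $\lambda'$ is strictly contactomorphic to a multiple $\lambda_\pm$ of $\lambda$, with $\lambda_-\le\lambda\le\lambda_+$.

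The new return map is $P'=P\circ Q$. Here $Q$ is supported in $\Delta$, and it rotates each circle about $z_k$ by at most one turn. Its derivative is bounded in terms of $\epsilon$ only. For either sign, we can choose $\vartheta_k$ so that $DQ=O_k$ on the inner disc of area $(1-\epsilon)|D_k|$.

**Proof of (a).** The tower is also a tower for $P'$. Let $\Sigma_0$ be the set of points of $P$-period less than $n$. It misses the tower. For large $n$, the complement of the union of $\Sigma_0$ and the tower has area $O(\epsilon)$. The exponent vanishes almost everywhere on $\Sigma_0$, because there are only countably many hyperbolic periodic orbits.

Define a function $w$ on $\Sigma$ as follows. Along the $P'$-orbit segment crossing the tower from a bottom point $x$, put $w=\frac1{2n}\log\|D(P')^{2n}(x)\|$. Put $w=0$ on $\Sigma_0$ and $w=\log M$ elsewhere. The exponent of $P'$ is at most the Birkhoff average of $w$.

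For large $n$ we have $w\le1+\log M$ everywhere. By (4.1), $w\le\epsilon$ off a set of area $O(\epsilon)$. So $\|\mathfrak l_\pm\|_*=O(\sqrt\epsilon)$. Periods are unchanged on $\Sigma_0$, at least $nt_0$ on the tower, and at least $t_0$ elsewhere. This gives the second inequality in (a).

**Proof of (b).** Use in (1.2) a connection on the normal bundle of the flow that is trivial in the flow box coordinates. Then the curvature term is unchanged, and so is the contribution of the orbits missing $\Delta$.

The other orbits contribute $\int_\Delta N$, up to an error at most $|\Delta|$. Here $N(z)$ is the number of turns of a chosen tangent vector from $z$ until the first return to $\Delta$. For the new flow, $|N'-N\circ Q|\le2$. Since $Q$ preserves area, $\mathrm{Ru}$ changes by $O(1/n)$.

**Proof of (c).** Over $D_k$, the region between the two hypersurfaces is symplectomorphic to $\{0<S<\mathcal K(z),\ 0<T<1\}$. Embed discs in the $(S,T)$ strip, preserving area, so that the circle enclosing area $S$ lies below a height arbitrarily close to $S$. This embeds in our region any compact subset of the open concave toric domain $\{\pi|\zeta|^2<\mathcal K(z)\}$, which has the same volume.

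The weight expansion fills that toric domain by balls [CCFHR], and the weights sum to at most $2|D_k|$ [Hu, §3.1]. Take the $a_i$ to be all these weights. Then $\sum a_i=O(1/n)$ and $\sum a_i^2=2\int\mathcal K=|V_\pm-V|$. ∎

**Proof of Theorem 1.** Take $\lambda_\pm$ from Lemma 5. Put $t=\sqrt{\mathrm{gr}(\sigma)/V}$. For each sign, put $d_i=\lfloor ta_i\rfloor$ and $k=\frac12\sum(d_i^2+d_i)$. Then
$$2k\le t^2|V_\pm-V|+t\epsilon,\qquad \sum d_ia_i\ge t|V_\pm-V|-\epsilon .$$
By (E1) and (E2), for large $t$,
$$c_{U^k\sigma}(\lambda_-)+t(V-V_-)-\epsilon\ \le\ c_\sigma(\lambda)\ \le\ c_{U^{-k}\sigma}(\lambda_+)-t(V_+-V)+\epsilon,$$
where each side uses its own $k$. Moreover $\mathrm{gr}(U^k\sigma)\ge t^2V_--t\epsilon$ and $\mathrm{gr}(U^{-k}\sigma)\le t^2V_++t\epsilon$. With (b), this gives
$$\mathfrak D(\lambda)\le\max_\pm\mathfrak D(\lambda_\pm)+2\epsilon .$$
Apply Proposition 4 to $\lambda_\pm$, use (a), and let $\epsilon\to0$. ∎

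## 5. Proof of Proposition 3

Put $h=r^{-1/2}$. From now on we use the metric $h^{-2}g$, and rescale $\lambda$, $R$ and $\phi_t$ so that $\lambda$ and $R$ have unit length. The quantities $f,\tau,V,\|f\|_*$ keep their original values. Set
$$L_0=h^{-0.49},\qquad L_1=h^{-0.54},\qquad \delta=hf,\qquad\bar\delta=(\operatorname{Av}\delta^2)^{1/2}.$$
For an operator $X$ with continuous kernel, put $\overline{\operatorname{tr}}\,X=\operatorname{Av}\operatorname{tr}X(x,x)$. Then $\operatorname{Tr}=\frac12Vh^{-3}\,\overline{\operatorname{tr}}$. So a bound $C\bar\delta\varepsilon^\theta$ on $\overline{\operatorname{tr}}$ is a bound $C\|f\|_*r\varepsilon^\theta$ on $\operatorname{Tr}$.

We write $\|\cdot\|_s$ for covariant Sobolev norms and $\langle\nu\rangle=(1+\nu^2)^{1/2}$. Our Fourier convention is $k(\nu)=\int\hat k(t)e^{it\nu}dt$.

### 5.1 A priori estimates

These are variants of the estimates in [T1, §2]. Equation (2.2) and the Weitzenböck formula give
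$$*F_A=\psi^\dagger\mathrm{cl}(\cdot)\psi-i\lambda+O(h^2),\qquad \nabla^*\nabla\psi+\big(|\psi|^2+i\,\mathrm{cl}(\lambda)\big)\psi=O(h^2)\psi .\tag{5.1}$$
The maximum principle gives $|\psi|^2\le1+O(h^2)$. Unit balls are nearly Euclidean, so elliptic bootstrapping in Coulomb gauge gives $|\nabla^k\psi|\le C_k$. Pairing the second equation with $\psi$ gives $\operatorname{Av}|\nabla\alpha|^2\le C\varepsilon$.

Write $\beta=\delta\beta_1$. By (2.1), the $\xi\otimes E$ component of the second equation reads
$$\nabla^*\nabla\beta_1+(1+|\psi|^2)\beta_1=\Upsilon\cdot\nabla\alpha+O(h)\cdot(\psi,\beta_1,\nabla\beta_1),\qquad|\nabla^k\Upsilon|\le C_k .$$
The maximum principle and elliptic regularity give $|\nabla^k\beta_1|\le C_k$. Pairing with $\beta_1$ gives $\operatorname{Av}|\beta_1|^2\le C\varepsilon$. Thus the triple $q=(1-|\alpha|^2,\nabla\alpha,\beta_1)$ satisfies
$$|\nabla^kq|\le C_k,\qquad\operatorname{Av}|q|^2\le C\varepsilon .\tag{5.2}$$

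Put $\omega_k=h^{1/2}+\sum_{i\le k}|\nabla^iq|$. The Dirac equation says $\mathrm{cl}(\nabla\alpha)\psi_0=-D_A\beta$. Up to constants, the two components of the left side are $\nabla_R\alpha$ and the antilinear part $\bar\partial\alpha$ of $\nabla\alpha|_\xi$. Also, up to $O(h^2)$, the form $\iota_RF_A$ is bilinear in $\alpha$ and $\beta$. Hence
$$|\nabla^kF_A|\le C_k\omega_k,\qquad|\nabla^k\iota_RF_A|+|\nabla^k\nabla_R\alpha|+|\nabla^k\bar\partial\alpha|\le C_k\,\delta\,\omega_{k+1}.\tag{5.3}$$

### 5.2 A complex-linear replacement for the Hessian

On $W=S_0\oplus(S_0\otimes E)$ define
$$H=\begin{pmatrix}-D_0&\sqrt2\,\bar\alpha\\ \sqrt2\,\alpha&D_A\end{pmatrix},\qquad P_u=H+uK\delta\quad(-1\le u\le1).$$
The isometry $(b,c)\mapsto\mathrm{cl}(b)\psi_0+c\psi_0$ carries $\mathcal S$ to $-D_0$, up to an endomorphism of norm at most $C|\nabla\psi_0|$. It carries $\Psi$ to $\alpha$, up to an error at most $C|\beta|$. So for a universal $K$,
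$$P_{-1}<h\mathcal L<P_1\tag{5.4}$$
as real operators.

Write $[H,\zeta]=\gamma(d\zeta)$ for functions $\zeta$, and put $Z=-i\gamma(\lambda)$. Then $Z=\pi_+-\pi_-$, where $\pi_\pm$ are the projections onto
$$W_+=\xi\oplus E\psi_0,\qquad W_-=\mathbb C\psi_0\oplus(\xi\otimes E).$$
If $\vartheta(R)=0$, then $\gamma(\vartheta)$ exchanges $W_+$ and $W_-$. So does the off-diagonal part of $H$.

We have $H^2=\nabla^*\nabla+\mathcal V$, where
$$\mathcal V=2|\alpha|^2+\begin{pmatrix}0&-\sqrt2\,\mathrm{cl}(\nabla\bar\alpha)\\ \sqrt2\,\mathrm{cl}(\nabla\alpha)&-\mathrm{cl}(*F_A)\end{pmatrix}+O(h^2).$$
By (5.3), the only entry of $\mathrm{cl}(\nabla\alpha)$ that is not $O(h)$ maps $\xi$ to $E\psi_0$. Consequently
$$\pi_-\mathcal V=\operatorname{diag}\big(2|\alpha|^2,\,1+|\alpha|^2\big)\pi_-+O(h),\qquad\mathcal V\ge2-C|q|-O(h).\tag{5.5}$$
For $|s|\le2$, the norms $\|w\|_s$ and $\|\langle P_u\rangle^sw\|$ are equivalent with universal constants.

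Next we use the variation formula for the eta invariant [APS, Gi]. Along a path $H_s$ with $\dot H_s$ of order zero and $H_s^2=\nabla^*\nabla+\mathcal V_s$, the change in $\frac12(\eta+\dim\ker)$ equals the spectral flow plus
$$\frac1{8\pi^2}\int ds\int_Y\operatorname{tr}\big(\dot H_s(\mathcal V_s-\mathrm{scal}/6)\big).$$
Start at $(A_\flat,0)$ and move the connection linearly to $A$. This contributes $\frac1{8\pi^2}\int a\wedge da$. Then turn on $\alpha$ linearly. This contributes zero, because Clifford multiplication is traceless. So the complex spectral flow to $H$ is
$$\mathrm{sf}_{\mathbb C}(H)=\tfrac12\big(\eta(H)+\dim\ker H\big)-\frac1{8\pi^2}\int a\wedge da+O(1).\tag{5.6}$$

The term involving $\mu$ in $\mathsf{cs}$ is at most $CVr\varepsilon^{1/2}$, by (2.2) and (5.2). By (5.4), (5.6) and monotonicity of spectral flow, Proposition 3 follows from
$$|\eta(H)|+\mathrm{sf}_{\mathbb C}\{P_u\}_{-1\le u\le1}\le C\|f\|_*\,r\,\varepsilon^\theta .\tag{5.7}$$

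To prove (5.7), fix a real odd Schwartz function $\varphi$ with $\hat\varphi$ supported in $\frac12\le|t|\le1$ and $\int_0^\infty\varphi(\nu)\,d\nu/\nu=1$. Then $\operatorname{sgn}\nu=\int_0^\infty\varphi(L\nu)\,dL/L$. We will estimate $\overline{\operatorname{tr}}\,\varphi(LH)$ at every length scale $L$.

### 5.3 An approximate reflection symmetry

Near a point $x$, use the coordinates $(t,z)\mapsto\phi_t(\exp_xz)$, with $z\in\xi_x$. Let $B_\ell$ be the coordinate ball of radius $\ell$, where $1\le\ell\le10L_1$. The function $\delta$ varies by less than a factor of $2$ on $B_\ell$, and in local estimates $\delta$ means $\delta(x)$.

Trivialize $S_0$ by $\psi_0$ and $\mathrm{cl}(e)\psi_0$, where $e$ is the normalized projection of $\partial_{z_1}$ to $\xi$. At the origin, the Christoffel symbols and the connection matrix are bounded by $C|\nabla R|\le C\delta$. Their derivatives are $O(h^2)$. So on $B_\ell$, the metric, the form $\lambda$ and the operator $D_0$ differ from the Euclidean metric, $dt$ and the flat Dirac operator by terms whose coefficients have $C^k$ norm at most $C_k\delta\ell$.

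Identify the fibres of $E$ along the $t$-lines by parallel transport. Let $(A',\alpha')$ be the $t$-independent extension of $(A,\alpha)|_{t=0}$. Then
$$A-A'=\int_0^t\iota_RF_A,\qquad\alpha-\alpha'=\int_0^t\nabla_R\alpha .\tag{5.8}$$
Define $H'$ like $H$, using the flat Dirac operator and $(A',\alpha')$. Then $H'=iZ\partial_t+\mathcal D'$, where $\mathcal D'$ is independent of $t$ and anticommutes with $Z$. So $H'$ anticommutes with the reflection
$$(\mathcal Rw)(t,z)=Z\,w(-t,z).$$
The Reeb flow preserves volume, so $\mathcal R$ is unitary and self-adjoint. By (5.3) and (5.8), for $w$ supported in $B_\ell$,
$$\|(H\mathcal R+\mathcal RH)w\|_1\le C\delta\ell\,\|w\|_2 .\tag{5.9}$$

### 5.4 The density of states

Let $P$ be any of the $P_u$, with orthonormal eigensections $w_k$ and eigenvalues $\nu_k$. Put
$$n_\Lambda(x)=\sum_{|\nu_k|\le\Lambda}|w_k(x)|^2,\qquad n^-_\Lambda(x)=\sum_{|\nu_k|\le\Lambda}|\pi_-w_k(x)|^2 .$$

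**Lemma 6.** *For $\Lambda\ge1$ we have $n_\Lambda\le C\Lambda^3$. For $1/L_0\le\Lambda\le1$ we have*
$$n_\Lambda\le C\Lambda,\qquad n_\Lambda^-\le C\Lambda^3,\qquad\operatorname{Av}n_\Lambda\le C\Lambda\,\varepsilon^{1/2}.$$

*Proof.* For the pointwise bounds it suffices to bound $|w(x)|^2$ and $|\pi_-w(x)|^2$, where $w$ is a unit vector in the spectral subspace $|P|\le\Lambda$. The case $\Lambda\ge1$ is the elliptic estimate on a ball of radius $1/\Lambda$.

Let $1/L_0\le\Lambda\le1$. Then $\|w\|_2\le C$, and any $O(h)$ term is at most $\Lambda^2$.

Let $p$ be the symmetric part of $iZ\nabla_R$. By §5.3 with $\ell=1$, the anticommutator of $p$ and $P-p$ has $O(h)$ coefficients. So $\|pw\|^2\le\|Pw\|^2+O(h)$, and hence $\|\nabla_Rw\|\le C\Lambda$. The one-dimensional Sobolev inequality on orbit segments of length $1/\Lambda$ now gives $\int_{B_1}|w|^2\le C\Lambda$. The same bound holds for $P^2w$. Interior regularity gives $|w(x)|^2\le C\Lambda$.

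By (5.5) and Kato's inequality,
$$d^*d\,|\pi_-w|\le|P^2w|+O(h)(|w|+|\nabla w|).$$
The right side has $L^2$ norm at most $C\Lambda^2$. The mean value inequality on a ball of radius $1/\Lambda$ gives $|\pi_-w(x)|\le C(\Lambda^{3/2}+\Lambda^{-1/2}\Lambda^2)$.

Finally, the second part of (5.5) gives $1\le C\int|q||w_k|^2$ when $|\nu_k|\le1$. So $\operatorname{Av}n_\Lambda\le C\operatorname{Av}(|q|n_\Lambda)\le C\Lambda\varepsilon^{1/2}$. ∎

### 5.5 Short scales

**Lemma 7.** *The function $U(L)=L^3\,\overline{\operatorname{tr}}\,\varphi(LH)$ extends smoothly to $L=0$, and*
$$\|U\|_{C^4[0,1]}\le C\bar\delta\,\varepsilon^{1/4},\qquad|U(L)|\le CL^C\bar\delta\,\varepsilon^{1/4}\quad(1\le L\le L_1).$$

*Proof.* First consider symmetric first-order operators $X$ on a fixed flat three-torus, with principal coefficients uniformly close to those of the flat Dirac operator. We claim that $\mathcal T(X)=\operatorname{tr}\varphi(X)(0,0)$ is a smooth function of the coefficients in $C^n$, for a fixed $n$, and that each derivative is bounded by a polynomial in $\|X\|_{C^n}$.

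To see this, write $\varphi(X)=(X+i)^{-2}\varphi_1(X)(X+i)^{-2}$, with $\varphi_1$ Schwartz, and express $\varphi_1(X)$ by the Helffer–Sjöstrand formula. By the resolvent identity, $\varphi_1(X)$ depends smoothly on $X$ as an operator on $L^2$. Likewise $(X+i)^{-1}$ depends smoothly on $X$ as an operator gaining one derivative. The elliptic estimates involved have polynomial constants. So $\varphi(X)$ is a smooth family of maps from the Sobolev space of order $-2$ to that of order $2$. This proves the claim.

Now fix $x$ and put $\ell=3\max(1,L)$. Trivialize $E$ radially on the disc $t=0$, with $\alpha(x)\ge0$. Conjugate $H$ by the square root of the volume density, so that it is symmetric for Lebesgue measure. On $B_\ell$ write
$$H=H_{\rm vac}+X_1+X_2+X_3 .$$
Here $H_{\rm vac}$ is the flat operator with trivial connection and $\alpha=1$. The term $X_1$ is $\operatorname{diag}(-G,G)$, where $G$ is the difference between $D_0$ and the flat Dirac operator. The term $X_2$ is $H'-H_{\rm vac}$. The remainder $X_3$ has order zero. It consists of the terms (5.8) and the change in Clifford multiplication applied to $A'$.

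Let $\Omega(x)=\sup_{B_\ell}\omega_{n+6}$. By (5.3) and (5.8), in the $C^{n+4}$ norm,
$$\|X_1\|\le C\delta\ell,\qquad\|X_2\|\le C\ell^C\Omega,\qquad\|X_3\|\le C\ell^C\delta\,\Omega .$$

Let $F(L;s_1,s_2,s_3)=L^3\operatorname{tr}\varphi\big(L(H_{\rm vac}+\sum s_iX_i)\big)(0,0)$. This is well defined by finite propagation speed. If the operator in parentheses is $\sum p^j(y)\partial_j+p^0(y)$, then $F$ is the value of $\mathcal T$ on $\sum p^j(Ly)\partial_j+Lp^0(Ly)$, cut off symmetrically to the flat Dirac operator between radii $2$ and $3$. In particular $F$ is smooth down to $L=0$.

The operator $H_{\rm vac}+s_1X_1$ anticommutes with the constant matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The operator $H_{\rm vac}+s_2X_2$ anticommutes with $\mathcal R$. Since $\varphi$ is odd,
$$F(L;s_1,0,0)=F(L;0,s_2,0)=0 .$$
Therefore
$$|F(L;1,1,1)|\le\sup|\partial_{s_1}\partial_{s_2}F|+\sup|\partial_{s_3}F|\le C\ell^C\delta\,\Omega .$$
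For $L\le1$, the same argument applies to $\partial_L^jF$ with $j\le4$.

By (5.2) and interpolation on unit balls, $\Omega(x)^4\le C\int_{B_{3\ell}}|q|^2+Ch^2$. So $\operatorname{Av}\Omega^4\le C\ell^3\varepsilon$. Average over $x$ and apply Cauchy–Schwarz. ∎

### 5.6 Intermediate scales

**Lemma 8.** *For $1\le L\le L_1$ we have $|\overline{\operatorname{tr}}\,\varphi(LH)|\le C\bar\delta\,L^{-0.35}$.*

*Proof.* **A divided difference formula.** Let $G$ be Schwartz, with $\hat G$ supported in $\frac12\le|t|\le1$. We claim that
$$\frac{G(\nu)-G(\nu')}{\nu-\nu'}=\sum_mc_m\,k_m(\nu)\,k_m'(\nu'),\qquad\sum|c_m|<\infty,\tag{5.10}$$
where in each term one factor is bounded by $\langle\cdot\rangle^{-10}$, the other is bounded by $\langle\cdot\rangle^{-1}$, and both have Fourier transform supported in $[-3,3]$.

Indeed, the left side equals
$$i\iint_{ss'>0}\operatorname{sgn}(s)\,\hat G(s+s')\,e^{is\nu+is'\nu'}\,ds\,ds'.$$
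The amplitude vanishes near the origin. So it is a finite sum of functions in $C_c^\infty((-2,2)^2)$, each multiplied by the indicator of a coordinate half-plane. Expand each smooth function in a Fourier series on $[-3,3]^2$ and multiply by a product cutoff. The coefficients decay rapidly, and (5.10) follows.

**Bounds on the factors.** Let $\mathsf a$ and $\mathsf b$ denote factors of the first and second kind. Let $\mathbf e$ be the Dirac mass at $x$ times a unit vector of $W_x$. Put $w=\mathsf a(LH)\mathbf e$ and $w'=\mathsf b(LH)\mathbf e$. Both are supported in $B_{4L}$, by finite propagation speed.

Since $0.9\cdot0.54<0.49$, Lemma 6 and monotonicity in $\Lambda$ give $n_\Lambda\le C\Lambda^{0.9}$ and $n^-_\Lambda\le C\Lambda^{2.7}$ for $1/L_1\le\Lambda\le1$. Summing dyadically over the spectrum gives
$$\|w\|_2+\|w'\|_{-1}\le CL^{-0.45}.\tag{5.11}$$
If the unit vector lies in $W_-$, then
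$$\|w\|_2\le CL^{-1.35},\qquad\|w'\|_{-1}\le CL^{-1}.\tag{5.12}$$
We now split the trace using $1=2\pi_-+Z$.

**The term $\pi_-$.** Cut $\mathcal R$ off by an even function equal to $1$ on $B_{5L}$. For a vector in $W_-$ we have $\mathcal R\mathbf e=-\mathbf e$, so
$$-2(\varphi(LH)\mathbf e,\mathbf e)=\big((\varphi(LH)\mathcal R+\mathcal R\varphi(LH))\mathbf e,\mathbf e\big).$$
Apply (5.10) with $G=\varphi$ at the points $(L\nu,-L\nu')$. It expresses the right side as a summable combination of terms $L\,\big((H\mathcal R+\mathcal RH)w,w'\big)$ and their conjugates. By (5.9) and (5.12),
$$|\operatorname{tr}\,\pi_-\varphi(LH)(x,x)|\le CL\cdot\delta L\cdot L^{-1.35}\cdot L^{-1}=C\delta L^{-0.35}.$$

**The term $Z$.** Take $G$ to be the Schwartz primitive of $\varphi$. For an endomorphism $X$, put $\mathcal Q(X)=\sum c_mk_m(LH)\,X\,k'_m(LH)$. This operator is trace class with continuous kernel. Computing in an eigenbasis gives
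$$\operatorname{Tr}\mathcal Q(Z)=\operatorname{Tr}Z\varphi(LH),\qquad \mathcal Q(\gamma(d\zeta))=L^{-1}[G(LH),\zeta].$$
The kernel of the commutator vanishes on the diagonal. So in computing $\mathcal Q(Z)(x,x)$ we may replace $iZ=\gamma(\lambda)$ by $\gamma(\lambda-dt)$, where $t$ is the coordinate centred at $x$, cut off outside $B_{5L}$.

On $B_{4L}$ this endomorphism exchanges $W_+$ and $W_-$, and its $C^1$ norm is at most $C\delta L$. So $|\operatorname{tr}\mathcal Q(Z)(x,x)|$ is bounded by a summable combination of terms
$$C\delta L\,\big(\|\pi_-w\|_1\|w'\|_{-1}+\|w\|_1\|\pi_-w'\|_{-1}\big).\tag{5.13}$$

To average these over $x$, we use the Hilbert–Schmidt identity
$$\operatorname{Av}\sum_{\mathbf e}\|\pi_-k(P)\mathbf e\|^2=\overline{\operatorname{tr}}\big(\pi_-|k|^2(P)\big),\tag{5.14}$$
where the sum runs over an orthonormal basis of $W_x$. It gives $\operatorname{Av}\|\pi_-w\|^2\le CL^{-2.7}$. Since $\|\pi_-w\|_1^2\le C\|\pi_-w\|\,\|w\|_2$, we get $\operatorname{Av}\|\pi_-w\|_1^2\le CL^{-1.8}$.

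Next split $\mathsf b(L\nu)$ into the parts $|\nu|\le1$ and $|\nu|>1$. Use (5.14) for the first part and $n_\Lambda\le C\Lambda^3$ for the second. This gives $\operatorname{Av}\|\pi_-w'\|_{-1}^2\le CL^{-2}$.

By (5.11) and Cauchy–Schwarz, the mean of (5.13) is at most $C\bar\delta L\,(L^{-1.35}+L^{-1.45})$. ∎

### 5.7 Long scales

Let $P$ be any of the $P_u$. Define the decreasing functions
$$N(L)=\overline{\operatorname{tr}}\,\langle LP\rangle^{-10},\qquad N^-(L)=\overline{\operatorname{tr}}\,\pi_-\langle LP\rangle^{-10}.$$
Call a pair $(\chi,T)$ *admissible* if $\chi\ge0$ is a smooth function, $T>0$, both are independent of $r$, and $\tau>T$ on $\operatorname{supp}\chi$. Constants in $O(\cdot)$ may depend on this pair.

**Lemma 9.** *Let $(\chi,T)$ be admissible. Let $k$ range over a bounded set of Schwartz functions with $\hat k$ supported in $\frac14\le|t|\le1$. For $1\le L\le T/h$,*
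$$\overline{\operatorname{tr}}\,\big(\chi\,k(LP)\big)=O\Big(\sqrt{N(L)N^-(L)}\Big).$$

*Proof.* By compactness there is $c>0$, independent of $r$ and $L$, such that $\phi_t$ displaces the ball $B(x,2cL)$ whenever $x\in\operatorname{supp}\chi$ and $L/4\le|t|\le L$. Choose $\zeta$ supported in this ball, equal to $1$ on $B(x,cL)$, with $|d\zeta|=O(1/L)$. Put $\zeta_s=\zeta\circ\phi_{-s}$.

For $w,w'\in L^2$ supported in $B(x,cL)$, set
$$I(s)=\big(\zeta_s\,e^{isP}w,\ e^{i(s-t)P}w'\big).$$
Then $I(0)=(e^{itP}w,w')$ and $I(t)=0$. The derivative $I'(s)$ is obtained by replacing $\zeta_s$ with the endomorphism $-R\zeta_s-i\gamma(d\zeta_s)$. This endomorphism is $O(1/L)$, and its block from $W_+$ to $W_+$ vanishes. Hence
$$|(e^{itP}w,w')|\le O(1/L)\int_{|s|\le L}\Big(\|\pi_-e^{isP}w\|\,\|w'\|+\|w\|\,\|\pi_-e^{isP}w'\|\Big)\,ds .\tag{5.15}$$

Choose a real Schwartz function $g_0$, with $\hat g_0$ supported in $[-c,c]$, such that $1-g_0$ vanishes to order $6$ at $0$. Put $g_1=(1-g_0)/\nu^6$. Then $g_1=O(\langle\nu\rangle^{-6})$, and $\hat g_1$ is supported in $[-c,c]$ by Paley–Wiener. We have
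$$k=\sum_{i,j\in\{0,1\}}g_i\,g_j\,\nu^{6(i+j)}k .$$
Write each $\nu^{6(i+j)}k$ as a Fourier integral, and apply (5.15) to $w=g_i(LP)\mathbf e$ and $w'=g_j(LP)\mathbf e$. Averaging over $x$, with Cauchy–Schwarz and (5.14), proves the lemma. ∎

Put $\Phi(\nu)=\int_1^\infty\varphi(L\nu)\,dL/L$. It is bounded and rapidly decreasing. The function $S=\operatorname{sgn}-\Phi$ is smooth, with $S'=\varphi(\nu)/\nu$. Fix a Schwartz function $\Theta$, with $\hat\Theta$ supported in $[-1,1]$, that majorizes $|\Phi|$, $|S'|$ and $1_{[-1,1]}$. Such a function is obtained by convolving a suitable rapidly decreasing majorant with a nonnegative band-limited Schwartz function.

**Lemma 10.** *If $\theta\le0.005$, then uniformly in $u$,*
$$\big|\overline{\operatorname{tr}}\,\Phi(L_1P)\big|+\overline{\operatorname{tr}}\,1_{\{0\}}(P)+L_1\,\overline{\operatorname{tr}}\big(\delta\,\Theta(L_1P)\big)\le C\bar\delta\,\varepsilon^\theta .$$

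*Proof.* Put $m(x)=L_0\operatorname{tr}\langle L_0P\rangle^{-10}(x,x)$. Lemma 6 gives $m\le C$ and $\operatorname{Av}m\le C\varepsilon^{1/2}$. So
$$\operatorname{Av}(\delta m)\le C\bar\delta\,\varepsilon^{1/4}.\tag{5.16}$$
Lemma 6 also gives $N(L_0)\le CL_0^{-1}$ and $N^-(L_0)\le CL_0^{-3}$.

Let $(\chi,T)$ be admissible and let $L_0\le L\le T/h$. Put $\ell_i=2^{-i}L$ for $0\le i\le I$, where $\ell_I\in[L_0,2L_0)$. A dyadic partition of unity in the Fourier variable gives
$$L\,\Theta(L\nu)=\sum_{i=0}^I\ell_i\,k_i(\ell_i\nu).$$
The $k_i$ lie in a fixed bounded set of Schwartz functions, and $\hat k_i$ is supported in $\frac14\le|t|\le1$ for $i<I$. By Lemma 9,
$$L\,\overline{\operatorname{tr}}\big(\chi\Theta(LP)\big)\le C\operatorname{Av}(\chi m)+\sum_{i<I}O\Big(\ell_i\sqrt{N(\ell_i)N^-(\ell_i)}\Big).\tag{5.17}$$

First take $\chi=1$, $T<\min\tau$ and $L\le L_1$. The sum is then $O(L_1L_0^{-2})=o(1)$. So $\operatorname{Av}n_\Lambda\le C\Lambda$ holds down to $\Lambda=1/L_1$, and $N(L_1)\le C/L_1$. Therefore
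$$\sqrt{N(L)N^-(L)}\le C(L_1L_0^3)^{-1/2}=Ch^{1.005}\qquad(L\ge L_1).$$
Insert this in Lemma 9 and in (5.17). For every admissible pair and $L_1\le L\le T/h$, we obtain
$$\overline{\operatorname{tr}}\big(\chi\varphi(LP)\big)=O(h^{1.005}),\qquad L\,\overline{\operatorname{tr}}\big(\chi\Theta(LP)\big)\le C\operatorname{Av}(\chi m)+O(h^{0.005}).\tag{5.18}$$

By (2.3), there is a finite partition of unity $\{\chi_i\}$, and there are times $T_i$, such that each $(\chi_i,T_i)$ is admissible and $1/T_i\le2f$ on $\operatorname{supp}\chi_i$. For each $i$ write
$$\Phi(L_1\nu)=\int_{L_1}^{T_i/h}\varphi(L\nu)\frac{dL}L+\Phi(T_i\nu/h).$$
Both $|\Phi(T_i\nu/h)|$ and $1_{\{0\}}(\nu)$ are at most $\Theta(T_i\nu/h)$. By (5.18), the first two terms in the lemma are at most
$$C\sum_i\frac h{T_i}\operatorname{Av}(\chi_im)+O(h^{1.004})\le C\operatorname{Av}(\delta m)+O(h^{1.004}).$$
The third term has the same bound, by (5.18) with $\chi=f$ and $T<\min\tau$. Now use (5.16) and $\varepsilon\ge h^{1/2}$. ∎

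### 5.8 Proof of (5.7)

**The eta invariant.** Let $\eta(s)$ be the eta function of $H$, and let $\mathfrak m(s)=\int_0^\infty\nu^{s-1}\varphi(\nu)\,d\nu$, so that $\mathfrak m(0)=1$. For $\operatorname{Re}s>3$,
$$\mathfrak m(s)\,\eta(s)=\int_0^\infty L^{s-1}\operatorname{Tr}\varphi(LH)\,dL .$$
Continue the integral over $[0,1]$ to $s=0$ by expanding $U(L)$ to third order. The cubic coefficient vanishes, because $\eta(s)$ is regular at $0$ [APS]. The continued value is bounded by $C\|U\|_{C^4[0,1]}$ times the volume factor. Thus
$$\frac{2h^3}V|\eta(H)|\le C\|U\|_{C^4[0,1]}+\int_1^{L_1}\big|\overline{\operatorname{tr}}\,\varphi(LH)\big|\frac{dL}L+\big|\overline{\operatorname{tr}}\,\Phi(L_1H)\big| .$$
By Lemmas 7 and 8, the middle term is at most
$$C\bar\delta\int_1^\infty\min\big(L^C\varepsilon^{1/4},\,L^{-0.35}\big)\frac{dL}L\le C\bar\delta\,\varepsilon^\theta$$
for a universal $\theta>0$. Lemmas 7 and 10 bound the other two terms in the same way.

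**The spectral flow.** Write $\operatorname{sgn}\nu=\Phi(L_1\nu)+S(L_1\nu)$ and follow the eigenvalues of $P_u$. This gives
$$2\,\mathrm{sf}_{\mathbb C}\{P_u\}\le\sum_\pm\Big(|\operatorname{Tr}\Phi(L_1P_{\pm1})|+\dim\ker P_{\pm1}\Big)+KL_1\int_{-1}^1\big|\operatorname{Tr}\big(\delta\,S'(L_1P_u)\big)\big|\,du .$$
Since $|S'|\le\Theta$, Lemma 10 bounds the right side by $C\|f\|_*\,r\,\varepsilon^\theta$.

This proves (5.7), and with it Proposition 3 and Theorem 1. ∎
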